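\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{Volume growth and asymptotic geometry of shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a noncompact shrinking gradient Ricci soliton with bounded
curvature, of any dimension $n$, has volume growth of integer order: the
volume of a ball of radius $r$ is comparable to $r^k$. Outside a set of
vanishing density, the soliton is modeled at infinity on products of $\R^k$
with closed solitons, and the mean value of its scalar curvature converges to
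$(n-k)/2$. The same argument shows that the volume of a closed Ricci flow with
a Type I singularity at time $T$ is comparable to $(T-t)^{(n-k)/2}$ for an
integer $k$.
\end{abstract}

\maketitle

The subject of this paper is the geometry at infinity of shrinking gradient
Ricci solitons. These are the complete connected manifolds $(M^n,g)$ that
carry a function $f$ with
\begin{equation*}
\Ric+\mathrm{Hess}(f)=\tfrac12\,g.
\end{equation*}
We write $S$ for the scalar curvature and normalize $f$ by
$S+|\nabla f|^2=f$. Every Type I singularity of the Ricci flow is modeled on
such a soliton with bounded curvature \cite{N,EMT}.

In dimension four, a good deal is known about the ends. Munteanu and Wang
\cite{MW1} proved that a bound on $S$ implies a bound on the full curvature,
and that the soliton is asymptotically conical if $S$ tends to zero. In
\cite{MW3} they treated the case that $S$ stays away from zero; see Li and
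Zhang \cite{LZ} for recent progress. These results rest on special features of
dimension three, where the curvature is determined by the Ricci tensor and the
solitons are classified. In higher dimensions, decay of the Ricci curvature
still forces a conical structure \cite{MW2}, and K\"ahler solitons carry an
algebraic fibration \cite{SZ}.

For general solitons, much less is known even about the volume. Its growth is
at most Euclidean by Cao and Zhou \cite{CZ}, and at least linear by Munteanu
and Wang \cite{MW0}. Zhang \cite{Z} improved the upper bound to $r^{n-2a}$
when $S\geq a$. If $S$ is constant, then $2S$ is an integer \cite{FG}; see
\cite{OW} for a recent rigidity theorem at the value $S=(n-1)/2$. These results
leave open whether the growth has a definite order, and which orders can occur.
Our first theorem answers both questions for solitons with bounded curvature.

\begin{theorem}\label{A}
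Let $(M^n,g,f)$ be a noncompact shrinking gradient Ricci soliton with bounded
curvature, and let $p\in M$. Then there are an integer $k$, with
$1\leq k\leq n$ and $k\neq n-1$, and a constant $C$ such that
\begin{equation*}
C^{-1}r^k\leq \Vol\,B_p(r)\leq C\,r^k\quad\text{for all }r\geq1.
\end{equation*}
The integer $k$ is the largest dimension of a Euclidean factor in a smooth
pointed limit of $(M,g,x_i)$, where $x_i$ is any sequence in $M$.
\end{theorem}

The spaces $S^{n-k}\times\R^k$ and $\R^n$ show that all these orders occur. In
dimension four, \cite{MW1} allows us to assume only that $S$ is bounded, and
the growth is then exactly linear, quadratic or quartic.

Our second theorem says that $k$ governs the geometry at almost every point
near infinity. By a \emph{cylinder} we mean a product $F^{n-k}\times\R^k$,
where $F$ is a closed shrinking soliton, normalized as above, or a point. We
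say that $(M,g,x)$ is \emph{$\eta$-close} to a pointed manifold if the ball of
radius $1/\eta$ in the latter embeds in $M$, with the base point going to $x$,
so that the metrics differ by less than $\eta$ in $C^{[1/\eta]+2}$.

\begin{theorem}\label{B}
Let $(M^n,g,f)$ and $k$ be as in Theorem \ref{A}. For each $\eta>0$, the
proportion of the volume of $B_p(r)$ taken up by the points $x$ at which
$(M,g,x)$ is $\eta$-close to a cylinder $F^{n-k}\times\R^k$ tends to one as
$r\to\infty$. Moreover,
\begin{equation*}
\lim_{r\to\infty}\frac{1}{\Vol\,B_p(r)}\int_{B_p(r)}S=\frac{n-k}{2}.
\end{equation*}
\end{theorem}

So the quantization of constant scalar curvature in \cite{FG} holds, in the
mean, for every soliton with bounded curvature. The exceptional set may be
unbounded, as one sees from the product of a nonflat conical soliton with a
line. The two theorems also replace the exponent $n-2a$ of \cite{Z} by its
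integer part. For example, $\liminf_{x\to\infty}S>0$ implies growth at most
$r^{n-2}$, and $\liminf_{x\to\infty}S>(n-2)/2$ implies linear growth.

The proofs take place on the associated Ricci flow, and apply equally to closed
manifolds.

\begin{theorem}\label{C}
Let $g(t)$, $0\leq t<T$, be a Ricci flow on a closed connected manifold $M^n$
with $|\mathrm{Rm}|\leq A/(T-t)$. Then there are an integer $k$, with
$0\leq k\leq n$ and $k\neq n-1$, and a constant $C$ such that
\begin{equation*}
C^{-1}(T-t)^{\frac{n-k}{2}}\leq\Vol(M,g(t))\leq C\,(T-t)^{\frac{n-k}{2}}.
\end{equation*}
\end{theorem}

For the K\"ahler--Ricci flow, the volume is a polynomial in $t$ for
cohomological reasons. Theorem \ref{C} shows that the order of vanishing is
quantized at every Type I singularity, with no complex structure present.

We should say what is not proved here. We do not settle the central question
of whether the scalar curvature of a shrinking soliton is always bounded, and
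we do not know whether our curvature hypothesis can be removed. Nor do we show
that the factor $F$ is unique, or that $r^{-k}\Vol\,B_p(r)$ converges.

The lower volume bound comes from a degree argument, and the upper bound is the
main difficulty. Quantitative stratification, developed for the Ricci flow by
Gianniotis \cite{G1} and Bamler \cite{Ba}, gives upper bounds of this type with
a small loss in the exponent. To remove the loss we follow the general strategy
of Naber and Valtorta \cite{NV} and of Cheeger, Jiang and Naber \cite{CJN}. That
is, we prove a packing estimate by induction on scales, using a splitting map
whose degeneration is controlled by the drop of a monotone quantity. This
strategy was brought to Type I flows by Gianniotis \cite{G2}, who obtained a
codimension two content estimate and $L^1$ curvature bounds, and to
cylindrical singularities of general flows by Fang and Li \cite{FL}. In our
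setting the factor $F$ is unknown and need not be rigid. We use only its
compactness, which follows from the maximality of $k$. Compactness yields a
linear recursion for the Hessian of a heat solution (Proposition
\ref{recursion}). It also lets us absorb the nonlocal terms in that recursion
by a Whitney type count in $\R^k$ (Proposition \ref{packing}).

\section{Blow-up limits}

In this section we fix notation and define $k$. By a \emph{Type I flow} we mean
a complete connected Ricci flow $(M^n,g(t))$, $-4\leq t<0$, with
\begin{equation}\label{typeI}
|\mathrm{Rm}|\leq A/|t|,\qquad \mathrm{inj}(M,g(t))\geq \sqrt{|t|}/A.
\end{equation}
The flow in Theorem \ref{C} becomes one after translation and scaling, by
Perelman's noncollapsing theorem \cite{P}. The flow generated by a soliton with
bounded curvature is one as well, since such a soliton is noncollapsed
\cite{CN,N}. By Shi's estimates, $g(t)$ has bounded geometry at scale
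$\sqrt{|t|}$ for $t\geq-1$.

We fix a Type I flow. The constants $c,C>0$ may depend on the flow and on
constants fixed earlier, but not on points, scales, or parameters that remain
to be chosen. For a \emph{level} $j\geq0$, put
\begin{equation*}
r_j=2^{-j},\quad t_j=-r_j^2,\quad I_j=[t_j,t_{j+1}],\quad
\rho_j=r_j^{-1}d_{t_j},\quad B_j(x,a)=\{\rho_j(x,\cdot)\leq a\}.
\end{equation*}
The distance distortion estimate \cite[Lemma 8.3]{P} gives $C_*\geq1$ such that
\begin{equation}\label{dist}
d_s\leq d_t+C_*\sqrt{|s|}\quad\text{for }s\leq t.
\end{equation}
Together with the curvature bound, this implies
\begin{equation}\label{nest}
\rho_i\leq 2^{i-j}\rho_j+C_*\quad\text{for }i\leq j,\qquad
C^{-1}\rho_j\leq\rho_{j+1}\leq C\rho_j.
\end{equation}
A \emph{unit ball of level $j$} is a set $B_j(x,1)$. Its $g(t_j)$-volume is
comparable to $r_j^n$. For fixed $a$ and $m$, a set $B_j(x,a)$ contains
boundedly many points with mutual distances $\rho_{j+m}\geq1$, and so is covered
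by boundedly many unit balls of level $j+m$.

Let $\Gamma(x,t;y,s)$ be the heat kernel of $\Box=\partial_t-\Delta$, and let
$d\nu_{x,t;s}=\Gamma(x,t;\cdot,s)\,dv_s$. For $-1\leq s<t<0$ and $\tau=t-s$,
\begin{equation}\label{gauss}
C^{-1}\tau^{-\frac n2}e^{-Cd_s^2(x,y)/\tau}\leq\Gamma(x,t;y,s)\leq
C\tau^{-\frac n2}e^{-d_s^2(x,y)/(C\tau)}.
\end{equation}
These bounds are standard for Type I flows; see \cite{MM} for closed manifolds.
We recall why they hold in general. The lower bound is Perelman's bound by the
reduced distance \cite{P,CTY}, tested on a path that rests at $x$ for half of
the time and then follows a $g(s)$-geodesic. It shows that the ball of radius
$\sqrt\tau$ about $x$ has definite $\nu_{x,t;s}$-measure. The Gaussian
concentration inequality of \cite{HN} and the local mean value inequality then
give the upper bound. In particular, $d_s(x,\cdot)/\sqrt{\tau}$ has uniformly
bounded exponential moments with respect to $\nu_{x,t;s}$.

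For each $x\in M$, choose a subsequential limit
$u_x=(4\pi|t|)^{-n/2}e^{-f_x}$ of $\Gamma(x,t';\cdot,t)$ as $t'\to0$. It solves
the conjugate heat equation, and
\begin{equation}\label{fx}
\frac{d_t^2(x,\cdot)}{C|t|}-C\leq f_x\leq \frac{C\,d_t^2(x,\cdot)}{|t|}+C.
\end{equation}
Define
\begin{equation*}
T_x=\Ric+\nabla^2f_x-\frac{g}{2|t|},\qquad
e_j(x)=\int_{I_j}\int_M|t|\,|T_x|^2u_x\,dv_t\,dt,\qquad
e_{[a,b]}=\sum_{j=a}^be_j.
\end{equation*}
By \eqref{gauss}, the $\mathcal W$-entropy of $\Gamma(x,t';\cdot,-1)$ is bounded
below, uniformly for $t'\geq-1/2$. Perelman's monotonicity formula \cite{P,CTY}
and Fatou's lemma therefore give a constant $Y$ with
\begin{equation}\label{Y}
\sum_{j\geq0}e_j(x)\leq Y\quad\text{for all }x\in M.
\end{equation}

A \emph{limit flow} is a smooth pointed limit of
$(M,r_{j_m}^{-2}g(r_{j_m}^2t),x_m)$, where $j_m\to\infty$ and the points $x_m$
are arbitrary. Limit flows are defined for all $t<0$ and satisfy
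\eqref{typeI}--\eqref{gauss}. If $\rho_{j_m}(x_m,z_m)$ is bounded, then the
functions $f_{z_m}$ subconverge smoothly to a function satisfying \eqref{fx}.
By a diagonal argument, pointed limits and blow-ups of limit flows are again
limit flows.

We define $k$ to be the largest integer such that some time slice of some
limit flow splits off $\R^k$. From now on, $N$ denotes a factor of dimension
$n-k$.

\begin{lemma}\label{compact}
If the time $s$ slice of a limit flow is $N\times\R^k$, then the flow is a
product $N(t)\times\R^k$ for $s\leq t<0$, and
\begin{equation*}
\mathrm{diam}\,N(t)\leq C_*\sqrt{|t|}.
\end{equation*}
Some limit flow has a cylinder as its time $-1$ slice. Also, $k\neq n-1$.
\end{lemma}

\begin{proof}
The product structure persists by uniqueness of flows with bounded curvature
\cite{ChZ}. Blow up the product flow at a fixed point as $t\to0$. By \eqref{Y},
applied to this flow, a subsequence converges to a flow whose time $-1$ slice is
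$F\times\R^k$, where $F$ is a shrinking soliton with bounded curvature.

Suppose that the diameter bound fails at some time. By \eqref{dist}, the
diameter of $N(t)$ stays away from zero as $t\to0$, so $F$ is noncompact. Its
potential $f$ has bounded Hessian, and has unbounded gradient by \eqref{fx}.
Choose $p_m\in F$ with $|\nabla f|(p_m)\to\infty$. On a pointed limit of
$(F,p_m)$, the functions $(f-f(p_m))/|\nabla f|(p_m)$ subconverge to a function
with parallel unit gradient. Thus a slice of a limit flow splits off
$\R^{k+1}$, which is impossible.

This proves the diameter bound, and with it the compactness of $F$. A flow of
dimension one is static, so the diameter bound also excludes $k=n-1$.
\end{proof}

If $k=0$, the lemma shows that $M$ is closed, with
$\mathrm{diam}(M,g(t))\leq C\sqrt{|t|}$ for small $|t|$. Then
$\Vol(M,g(t))$ is comparable to $|t|^{n/2}$. We therefore assume $k\geq1$ in
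what follows.

\section{Hessian estimates}

In this section we show that a solution of the heat equation with values in
$\R^k$ continues to separate points, as long as the flow stays close to a
product in a square summable sense.

Call $\phi=(\phi^1,\dots,\phi^k)$ \emph{admissible from level $i$} if it is a
bounded solution of $\Box\phi=0$ on $M\times[t_{i-1},0)$ with
$|\nabla\phi^a|\leq2$. As $\Box|\nabla\phi^a|^2=-2|\nabla^2\phi^a|^2$, it is
enough to have this bound initially. By \eqref{gauss},
$|\phi(x,t)-\phi(x,s)|\leq C\sqrt{t-s}$. So $\phi(\cdot,t)$ converges uniformly
to a continuous map $\phi_0$ as $t\to0$, and there is $c_1$ such that, for
$j\geq i-1$,
\begin{equation}\label{lip}
|\phi_0-\phi(\cdot,t_j)|\leq c_1r_j,\qquad
|\phi_0(x)-\phi_0(y)|\leq C\,(\rho_j(x,y)+1)\,r_j.
\end{equation}
For $j\geq i$, set
\begin{equation*}
G^{ab}=\langle\nabla\phi^a,\nabla\phi^b\rangle,\qquad
h_j(x)=\max_a\,\sup_{t\in I_j}\sqrt{|t|}\,|\nabla^2\phi^a|(x,t).
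\end{equation*}
For any nonnegative function $w_j$ attached to level $j$, we write
\begin{equation*}
\bar w_j(x)=\sup_{y\in M}e^{-\rho_j(x,y)}w_j(y).
\end{equation*}
Interior estimates give $h_j\leq C$. The Hessian $H$ of a heat solution
satisfies the Lichnerowicz heat equation, so that $\Box|H|\leq C|H|/|t|$.
Hence, by \eqref{gauss} and \eqref{nest},
\begin{equation}\label{crude}
\bar h_{j+m}\leq C(m)\,\bar h_j\quad\text{for }m\geq0.
\end{equation}

We measure the failure of splitting as follows. Let $R_0\geq1$ be a parameter.
Consider the times $t\in[t_j/2,t_{j+1}]$ and the smooth maps
$\varphi:B\to\R^k$, where $B$ is the $g(t)$-ball of radius $R_0\sqrt{|t|}$ about
$x$, for which
$|\langle\nabla\varphi^a,\nabla\varphi^b\rangle-\delta_{ab}|\leq1/R_0$ on $B$.
Let $\beta_j(x)^2$ be the infimum of $1$ and of all the numbers
\begin{equation*}
|t|^{1-\frac n2}\int_B|\nabla^2\varphi|^2\,dv_t.
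\end{equation*}

\begin{proposition}\label{recursion}
There are $R_0$, an integer $L\geq1$ and $C$ such that, for all large $j$ and
all $\phi$ admissible from a level $i\leq j$,
\begin{equation*}
\bar h_{j+L}\leq\tfrac12\,\bar h_j+C\,\bar\beta_j\quad\text{on }M.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\theta=\frac12e^{-C_*}$. It suffices to prove the pointwise estimate
\begin{equation}\label{pointwise}
h_{j+L}(y)\leq\theta\,\bar h_j(y)+C\beta_j(y).
\end{equation}
Indeed, $\bar h_j(y)\leq e^{\rho_j(x,y)}\bar h_j(x)$ and
$e^{-\rho_{j+L}}\leq e^{C_*}e^{-\rho_j}$, so the proposition follows from
\eqref{pointwise} by taking a weighted supremum over $y$. We may treat one
component of $\phi$ at a time.

We first consider the model case. Let a limit flow be a product
$N(t)\times\R^k$ for $t\geq s$, where $s\in[-1/2,-1/4]$. Denote the flat
coordinates by $v$, and let $x$ be a point with $v(x)=0$. Suppose that $\psi$ is
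a function at time $s$ with $|\nabla^2\psi|\leq2e^{\rho_0(x,\cdot)}$, and extend
it as the heat solution of exponential growth. We claim that
\begin{equation}\label{model}
\sqrt{|t|}\,|\nabla^2\psi|(x,t)\leq C|t|^{\alpha}\quad\text{for }t\geq s/2,
\end{equation}
where $\alpha\in(0,1/2]$ and $C$ depend only on $n$ and $A$.

Each derivative $\partial\psi/\partial v^a$ is a heat solution, so the norm of
its gradient is a subsolution. This bounds by $C$ all components of
$\nabla^2\psi(x,t)$ that involve a flat direction.

For the other components, let $\chi$ be any heat solution on $N(t)$ and put
$P(t)=\sup_N|\nabla\chi|(\cdot,t)$, which is nonincreasing. At time $t/2$, we
have $|\nabla^2\chi|\leq CP(t)/\sqrt{|t|}$, and $\nabla\chi$ vanishes somewhere
because $N$ is compact. So $|\nabla\chi|\leq P(t)/2$ on a ball of radius
$c\sqrt{|t|}$. By \eqref{gauss} and Lemma \ref{compact}, this ball has
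$\nu_{y,t/8;t/2}$-measure at least $c$ for every $y\in N$. Hence
$P(t/8)\leq(1-c)P(t)$. Iterating, we obtain
$\sqrt{|t|}\,|\nabla^2\chi|\leq C|t|^\alpha P(s)$ for $t\geq s/2$. Now the
restriction of $\psi(\cdot,t)$ to $N\times\{0\}$ is a Gaussian average over $v$
of the heat solutions on $N$ with initial data $\psi(\cdot,v,s)$. These data
have gradient at most $Ce^{C|v|}$, again because the gradient vanishes somewhere
on $N$ and the diameter is bounded. This proves \eqref{model}.

Fix $L\geq2$ so that the right side of \eqref{model} is at most $\theta/2$ on
$I_L$. Suppose that \eqref{pointwise} fails for $R_0=C=m$, for a solution
$\phi_m$, at a point $x_m$ and a level $j_m\to\infty$. Rescale so that this level
becomes $0$, and put $E_m=\bar h_0(x_m)\leq C$. By \eqref{crude}, we have
$E_m>0$ and $\beta_0(x_m)/E_m\to0$. So there are times $s_m$ and maps
$\varphi_m$ as in the definition of $\beta_0(x_m)$, with $\varphi_m(x_m)=0$,
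such that $\|\nabla^2\varphi_m\|_{L^2}=o(E_m)$.

Pass to a limit flow, with $s_m\to s$. The maps $\varphi_m$ subconverge locally
uniformly to a map with parallel orthonormal gradients. So the time $s$ slice is
$N\times\R^k$ with $\varphi_m\to v$, and Lemma \ref{compact} applies. By
\eqref{crude} and interior estimates, $\nabla^2\phi_m/E_m$ subconverges smoothly
for $t>-1$. The limit $H$ is a solution of the Lichnerowicz heat equation of
exponential growth, with $|H(\cdot,s)|\leq2e^{\rho_0(x,\cdot)}$.

We claim that $H(\cdot,s)$ is a Hessian. Let $\Omega_a=N\times\{|v|<a\}$, viewed
as a domain in the approximating manifolds. Write
\begin{equation*}
\psi_m=\phi_m(\cdot,s_m)-b_m-c_m\cdot\varphi_m,
\end{equation*}
where $b_m\in\R$ and $c_m\in\R^k$ make $\psi_m$ orthogonal to
$1,\varphi_m^1,\dots,\varphi_m^k$ in $L^2(\Omega_1)$. The vectors $c_m$ are
bounded, since $|\nabla\phi_m|\leq2$. The only functions on $\Omega_a$ with zero
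Hessian are the affine functions of $v$. So the usual argument with Rellich's
theorem gives, for each $a\geq1$ and all large $m$,
\begin{equation*}
\|\psi_m\|_{W^{2,2}(\Omega_a)}\leq C(a)\|\nabla^2\psi_m\|_{L^2(\Omega_a)}
\leq C(a)E_m.
\end{equation*}
A weak limit $\psi$ of $\psi_m/E_m$ satisfies $\nabla^2\psi=H(\cdot,s)$, as
claimed.

By uniqueness, $H$ is the Hessian of the heat solution that starts from $\psi$.
Then \eqref{model} gives $\limsup h_L(x_m)/E_m\leq\theta/2$, which contradicts
the failure of \eqref{pointwise}.
\end{proof}

We now fix $R_0$ and $L$, and put
\begin{equation*}
K=C_*+2c_1+3.
\end{equation*}
Say that $\phi$, admissible from level $i$, is an \emph{$\epsilon$-chart at
$(x,i)$} if
\begin{equation*}
|G(y,t_i)-\mathrm{Id}|+h_i(y)\leq\epsilon\,e^{\rho_i(x,y)}\quad\text{for all }y\in M.
\end{equation*}

\begin{lemma}\label{embed}
There is $\epsilon\in(0,1)$ such that the following holds for large $i$. Let
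$\phi$ be an $\epsilon$-chart at $(x,i)$, let $J\geq i$, and suppose that
$\sum_{i\leq j<J}\bar\beta_j(x)^2\leq2\epsilon$. Then
\begin{equation*}
|\phi_0(x)-\phi_0(y)|\geq r_J\quad\text{whenever }\rho_i(x,y)\leq K<\rho_J(x,y).
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{crude}, $\bar h_j(x)\leq C\epsilon$ for $i\leq j<i+L$. Proposition
\ref{recursion} gives
$\bar h_{j+L}^2\leq\frac12\bar h_j^2+C\bar\beta_j^2$. Summing over $j$, we find
\begin{equation*}
\sum_{j=i}^J\bar h_j(x)^2\leq C\epsilon.
\end{equation*}
Since $\Box G^{ab}=-2\langle\nabla^2\phi^a,\nabla^2\phi^b\rangle$, Duhamel's
formula and \eqref{gauss} imply that, for $i\leq j\leq J$,
\begin{equation*}
|G(x,t_j)-\mathrm{Id}|\leq C\epsilon+C\sum_{i\leq j'<j}\bar h_{j'}(x)^2\leq C\epsilon.
\end{equation*}

Let $j\in(i,J]$ be the first level with $\rho_j(x,y)>K$. By \eqref{nest},
$\rho_j(x,y)\leq CK$. We claim that, if $\epsilon$ is small and $i$ is large,
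\begin{equation*}
|\phi(x,t_j)-\phi(y,t_j)|\geq(\rho_j(x,y)-C_*-1)\,r_j.
\end{equation*}
Otherwise, take counterexamples with $\epsilon\to0$ and $i\to\infty$, and rescale
level $j$ to level $0$. Up to additive constants, the maps $\phi(\cdot,t_j)$
subconverge to the projection of a product $N\times\R^k$ onto $\R^k$. As
$\mathrm{diam}\,N\leq C_*$, this is a contradiction. The claim and \eqref{lip}
give $|\phi_0(x)-\phi_0(y)|\geq(K-C_*-1-2c_1)r_j\geq r_J$.
\end{proof}

From now on, $\epsilon$ is fixed.

\section{Volume lower bound}

Call $(x,j)$ an \emph{$\eta$-neck} if $(M,r_j^{-2}g(t_j),x)$ is $\eta$-close to a
cylinder $F\times\R^k$ with $\mathrm{diam}\,F\leq C_*$. By Lemma \ref{compact},
there are $\eta$-necks of arbitrarily large level for every $\eta>0$. Call a set
\emph{$J$-separated} if its distinct points satisfy $\rho_J>K$. In this section
we show that a neck keeps its $k$ dimensions at all later times.

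\begin{lemma}\label{neck}
There are $\eta_0,c_0>0$ and $K_0\geq2$ such that the following holds if $j$ is
large and $(x,j-1)$ is an $\eta_0$-neck.
\begin{enumerate}
\item There is a map $\phi$, admissible from level $j$, that is an
$\epsilon$-chart at $(y,j)$ for all $y\in B_j(x,K)$.
\item For $J\geq j$, every maximal $J$-separated subset of $M$ has at least
$c_0\,2^{k(J-j)}$ points in $B_j(x,K_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $r_j=1$, and let $v$ be the flat coordinate on the approximating
cylinder at time $t_{j-1}$, with $v(x)=0$. Choose a smooth, compactly supported,
$1$-Lipschitz map $\zeta:\R^k\to\R^k$ that is the identity on a ball of radius
$a$ about the origin. Since $F$ is compact, $\zeta(v)$ has compact support. If
$\eta_0$ is small, we can transplant it to $M$ and extend it by zero. Let $\phi$
be the heat solution with this value at time $t_{j-1}$. It is admissible from
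level $j$.

Let $a\to\infty$, $\eta_0\to0$ and $j\to\infty$. Then $\phi$ subconverges to the
solution $v$ on a product flow, smoothly after the initial time. Thus
$|G(\cdot,t_j)-\mathrm{Id}|+h_j$ tends to zero at bounded distance from $x$, and
it is uniformly bounded on $M$. This proves (1) for suitable $a$ and $\eta_0$.

We may assume that $a>2c_1+2$. Let $D$ be the transplanted disk
$\{q\}\times\{|v|\leq2c_1+2\}$ through $x$. By \eqref{lip},
$|\phi_0-v|\leq2c_1$ on $D$. By degree theory, $\phi_0(D)$ contains the unit ball
of $\R^k$. Let $X$ be a maximal $J$-separated set. Every point of $D$ is within
$\rho_J$-distance $K$ of a point of $X$. By \eqref{nest}, the latter lies in
$B_j(x,K_0)$ for a fixed $K_0$. By \eqref{lip}, the balls of radius $Cr_J$ about
the points of $\phi_0(X\cap B_j(x,K_0))$ cover the unit ball of $\R^k$. This
gives (2).
\end{proof}

Fix one such neck. The unit balls of level $J$ about the points in (2) are
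disjoint, and they all lie in the compact set $\Omega_0=B_j(x,K_0+C_*+1)$.
Consequently, for $t$ near $0$,
\begin{equation}\label{lower}
\Vol_{g(t)}(\Omega_0)\geq c\,|t|^{\frac{n-k}{2}}.
\end{equation}

\section{Volume upper bound}

In this section we prove the matching upper bound, and deduce Theorems \ref{A}
and \ref{C}. We begin by bounding $\beta_j^2$ in terms of the entropy drop. It is
essential that this bound is linear.

\begin{lemma}\label{spread}
For each $a\geq1$ there is $C_0=C_0(a)$ with the following property. Given an
integer $\ell\geq1$ and numbers $R,\eta>0$, there are $\delta>0$ and $C'$ such
that the following holds for large $j$. Suppose that $E\subset B_j(x,a)$
consists of more than $C_0\,2^{(k-1)\ell}$ points with mutual distances
$\rho_{j+\ell}\geq1$, and that
\begin{equation*}
e_{[j-1,j+\ell]}(z)\leq\omega\leq\delta\quad\text{for all }z\in E.
\end{equation*}
Then $(x,j')$ is an $\eta$-neck for $j-1\leq j'\leq j+\ell$, and
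$\beta_j^2\leq C'\omega$ on $B_j(x,R)$.
\end{lemma}

\begin{proof}
We may assume that $E$ has the smallest allowed cardinality. Suppose that the
lemma fails along a sequence with $\delta\to0$, $C'\to\infty$ and $j\to\infty$.
Rescale level $j$ to level $0$ and pass to a limit. We obtain a finite set $E$
in a limit flow, with $T_z=0$ on $[t_{-1},t_{\ell+1}]$ for every $z\in E$.

Let $\psi=f_z-f_{z'}$, where $z,z'\in E$. On this time interval,
$\nabla^2\psi=0$, and so $\Ric(\nabla\psi)=0$. The conjugate heat equation gives
$\partial_t\psi=\langle\nabla f_z+\nabla f_{z'},\nabla\psi\rangle$. Therefore
\begin{equation*}
\partial_t\,d\psi=(\nabla^2f_z+\nabla^2f_{z'})(\nabla\psi,\cdot)=d\psi/|t|,
\end{equation*}
which says that $|t|\,d\psi$ does not depend on $t$. These parallel forms split
the flow as $N'(t)\times\R^{k'}$, where $k'\leq k$ is the dimension of their
span. Each $f_z(\cdot,t)$ is the sum of a quadratic polynomial on $\R^{k'}$ and a
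function on $N'$ that does not depend on $z$.

Let $q$ be a minimum point of the latter function at time $t_\ell$. Then every
$f_z(\cdot,t_\ell)$ has a minimum point on $\{q\}\times\R^{k'}$. By \eqref{fx},
this point is within distance $Cr_\ell$ of $z$. The flat coordinates of the
points of $E$ lie in a ball of radius $a$. Hence $\#E\leq C(a)2^{k'\ell}$. We
take $C_0$ to be this constant $C(a)$, and conclude that $k'=k$. By Lemma
\ref{compact}, the normalized slices of the limit are cylinders with
$\mathrm{diam}\,F\leq C_*$. So the assertion about necks holds far along the
sequence.

We can now choose $z_0,\dots,z_k\in E$ and constants $c^a_b$ so that the
functions
\begin{equation*}
\varphi^a=|t|\sum_{b=1}^kc^a_b\,(f_{z_b}-f_{z_0})
\end{equation*}
have orthonormal gradients in the limit, for all $t\in I_0$. Define $\varphi^a$
on the approximating flows by the same formula. Far along the sequence, they
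satisfy the gradient condition in the definition of $\beta_0(y)$ for all
$y\in B_0(x,R)$. Moreover,
\begin{equation*}
\nabla^2\varphi^a=|t|\sum_{b=1}^kc^a_b\,(T_{z_b}-T_{z_0}).
\end{equation*}
By \eqref{fx}, the functions $u_{z_b}$ have a fixed positive lower bound on the
region in question. Averaging over $t\in[-1/2,-1/4]$, we find that
$\beta_0(y)^2$ is at most a fixed multiple of $\omega$. This is a contradiction.
\end{proof}

By \eqref{nest}, we can fix $K'\geq K$ so that $B_j(x,K)\subset B_{j+1}(x,K')$
for all $x$ and $j$. The next result is the main step of the paper.

\begin{proposition}\label{packing}
There are $\ell\geq1$, $\delta>0$ and $C_1$ such that the following holds for
large $i$. Let $\cC$ be a finite subset of a unit ball of level $i$. Suppose that
each $x\in\cC$ is assigned a level $j_x\geq i$ and a point $x^*\in M$, so that
\begin{enumerate}
\item[(a)] $\rho_{\min(j_x,j_y)}(x,y)>K$ for distinct $x,y\in\cC$;
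\item[(b)] $\rho_{j_x}(x,x^*)\leq K'$;
\item[(c)] $e_{[i-1,\,j_x+\ell]}(x^*)\leq\delta$.
\end{enumerate}
Then
\begin{equation*}
\sum_{x\in\cC}r_{j_x+\ell}^k\leq C_1r_i^k.
\end{equation*}
\end{proposition}

\begin{proof}
We will choose $C_1\geq1$, then $\ell$, then an auxiliary radius $R>K$, and then
$\delta$. The constants denoted by $C$ do not depend on these four numbers. Let
$m_j$ be the measure that gives mass $r_{j_x+\ell}^k$ to each $x\in\cC$ with
$j_x\geq j$, and let $m=m_i$.

We use induction on $\max j_x-i$. If some $j_x$ equals $i$, then $\cC$ is a single
point by (a), and there is nothing to prove. Otherwise $m=m_{i+1}$. The induction
hypothesis gives $m_j(B_j(y,1))\leq C_1r_j^k$ for all $y$ and all $j>i$. A
covering argument then gives $m(\cC)\leq CC_1r_i^k$. For $a\geq1$, apply
\eqref{nest} at level $\max(i,j-\lceil\log_2a\rceil)$ to obtain
\begin{equation}\label{rough}
m_j(B_j(y,a))\leq CC_1a^kr_j^k,\qquad
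\int e^{-\rho_j(y,\cdot)/3}\,dm_j\leq CC_1r_j^k
\end{equation}
for all $y$ and all $j\geq i$.

\medskip
\noindent\textbf{Step 1. Balls of large mass.}
For $x\in\cC$ and $j\geq i$, call $(x,j)$ \emph{heavy} if
$m_j(B_j(x,K))>r_j^k$, and \emph{light} otherwise. Put
\begin{equation*}
\Delta_j(z)=e_{[j-1,j+\ell]}(z^*),\qquad
\omega_j(x)=r_j^{-k}\int_{B_j(x,K)}\Delta_j\,dm_j.
\end{equation*}
By (c), $\Delta_j(z)\leq\delta$ if $i\leq j\leq j_z$.

Suppose that $(x,j)$ is heavy. The points $z\in B_j(x,K)$ with
$\Delta_j(z)\leq2\omega_j(x)$ have $m_j$-mass at least $r_j^k/2$. By (b) and
\eqref{nest}, the corresponding points $z^*$ lie in $B_j(x,K+K'+C_*)$.

We claim that the points $z$ for which $z^*$ lies in a given unit ball of level
$j+\ell$ have $m_j$-mass at most $CC_1r_{j+\ell}^k$. For those with
$j_z\geq j+\ell$, this follows from (b) and \eqref{rough}. For each
$j'\in[j,j+\ell)$, there are at most $C$ such points with $j_z=j'$, by (a), (b)
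and \eqref{nest}. Together they contribute at most
$C\sum_{j'\geq j}r_{j'+\ell}^k\leq Cr_{j+\ell}^k$. This proves the claim.

It follows that we can select $2^{k\ell}/(CC_1)$ or more of the points $z^*$ with
mutual distances $\rho_{j+\ell}\geq1$. Choose $\ell$, depending on $C_1$, so that
this number exceeds $C_0(K+K'+C_*)\,2^{(k-1)\ell}$. For small $\delta$, Lemma
\ref{spread} shows that $(x,j-1)$ is an $\eta_0$-neck and that
\begin{equation}\label{heavy}
\beta_j^2\leq C'\min\{\delta,2\omega_j(x)\}\quad\text{on }B_j(x,R),
\end{equation}
where $C'$ depends on $\ell$ and $R$. In particular,
$\bar\beta_j(x)^2\leq C'\delta+e^{-2R}$. We require this to be at most
$\epsilon$.

\medskip
\noindent\textbf{Step 2. The stopping level.}
We may assume that $m(\cC)>r_i^k$. Then $(x,i)$ is heavy for every $x\in\cC$. By
Step 1 and Lemma \ref{neck}, there is a map $\phi$ that is an $\epsilon$-chart at
$(x,i)$ for all $x\in\cC$. Let $s(x)$ be the first level $j\geq i$ such that
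\begin{equation*}
(x,j)\text{ is light}\qquad\text{or}\qquad
\sum_{i\leq j'<j}\bar\beta_{j'}(x)^2>\epsilon.
\end{equation*}
By (a), $(x,j_x)$ is light, so $i<s(x)\leq j_x$. Put
\begin{equation*}
\Sigma(x)=\sum_{i\leq j<s(x)}\bar\beta_j(x)^2.
\end{equation*}
The last term of this sum is at most $\epsilon$ by Step 1, so
$\Sigma(x)\leq2\epsilon$. Lemma \ref{embed} now gives
\begin{equation}\label{sep}
|\phi_0(x)-\phi_0(y)|\geq r_j\quad\text{if }x\in\cC,\ i\leq j\leq s(x),\
\rho_i(x,y)\leq K<\rho_j(x,y).
\end{equation}

Let $\cC'$ be the set of $x\in\cC$ for which $(x,s(x))$ is light. Go through
$\cC'$ in order of increasing $s(x)$, and keep $x$ if $\rho_{s(y)}(y,x)>K$ for all
points $y$ kept before. By \eqref{sep} and \eqref{lip}, the open Euclidean balls
of radius $r_{s(y)}/2$ about the images $\phi_0(y)$ of the kept points are
disjoint, and lie in a ball of radius $Cr_i$. Every $x\in\cC'$ belongs to
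$B_{s(y)}(y,K)$ for a kept point $y$ with $s(y)\leq s(x)\leq j_x$. As these balls
are light,
\begin{equation}\label{light}
m(\cC')\leq\sum_{y\text{ kept}}r_{s(y)}^k\leq C_2r_i^k,
\end{equation}
where $C_2$ does not depend on $C_1$, $\ell$, $R$ or $\delta$. We set
$C_1=C_2+1$.

On $\cC\setminus\cC'$ we have $\Sigma>\epsilon$. It therefore remains to prove
that
\begin{equation}\label{goal}
\int\Sigma\,dm\leq\epsilon\,r_i^k.
\end{equation}

\medskip
\noindent\textbf{Step 3. The local contribution.}
For $j\geq i$, put
\begin{equation*}
\cC_j=\{x\in\cC:s(x)>j\},\qquad Z_j=\{y\in M:\rho_j(y,\cC_j)\geq R\}.
\end{equation*}
Then $\int\Sigma\,dm=\sum_j\int_{\cC_j}\bar\beta_j^2\,dm_j$. If $y\notin Z_j$,
then $y\in B_j(x',R)$ for some $x'\in\cC_j$. Since $(x',j)$ is heavy,
\eqref{heavy} bounds $\beta_j(y)^2$ by
$2C'r_j^{-k}\int_{B_j(y,R+K)}\Delta_j\,dm_j$. On $Z_j$ we use $\beta_j\leq1$.
Thus, for $x\in\cC_j$,
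\begin{equation}\label{split}
\bar\beta_j(x)^2\leq C''r_j^{-k}\int e^{-2\rho_j(x,z)}\Delta_j(z)\,dm_j(z)
+e^{-2\rho_j(x,Z_j)},
\end{equation}
where $C''$ depends on $\ell$ and $R$. The last term is zero if $Z_j$ is empty.

Integrate the first term in $x$, use \eqref{rough}, and sum over $j$. By (c),
$\sum_{i\leq j\leq j_z}\Delta_j(z)\leq(\ell+2)\delta$ for each $z$. So the total
contribution of the first term to $\int\Sigma\,dm$ is at most
\begin{equation}\label{local}
CC_1^2\,C''(\ell+2)\,\delta\,r_i^k.
\end{equation}

\medskip
\noindent\textbf{Step 4. The distant contribution.}
Let $\cB_j$ be a maximal $j$-separated subset of
$\{x\in\cC_j:\rho_j(x,Z_j)=R\}$. Let $x\in\cC_j$, and let $y$ be a nearest point
of $Z_j$, at distance $d=\rho_j(x,y)\geq R$. Then $\rho_j(y,\cC_j)=R$, since
otherwise $Z_j$ would contain a point closer to $x$. So some $x'\in\cB_j$
satisfies $\rho_j(x,x')\leq d+R+K\leq3d$. Hence
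$e^{-2d}\leq e^{-R}e^{-\rho_j(x,x')/3}$, and \eqref{rough} gives
\begin{equation}\label{tail}
\sum_j\int_{\cC_j}e^{-2\rho_j(x,Z_j)}\,dm_j(x)\leq
CC_1e^{-R}\sum_j\#\cB_j\,r_j^k.
\end{equation}

We estimate the last sum in $\R^k$. For $x\in\cB_j$, choose $y_{x,j}\in Z_j$ with
$\rho_j(x,y_{x,j})=R$. Let $U_{x,j}$ be the Euclidean ball of radius $r_j/4$ about
$\phi_0(y_{x,j})$. By \eqref{lip}, it lies within distance $CRr_j$ of
$\phi_0(x)$. In particular, all these balls lie in a single ball of radius
$CRr_i$.

For fixed $j$, the points $\phi_0(x)$, $x\in\cB_j$, are at mutual distances at
least $r_j$, by \eqref{sep}. So a point of $\R^k$ lies in at most $CR^k$ balls of
any one level.

Let $q=\lceil\log_2(CR)\rceil$, with $C$ large. Suppose that $j\geq i+q$ and
$x\in\cB_j$. For every $x'\in\cC_j$, \eqref{nest} gives
\begin{equation*}
\rho_i(x',y_{x,j})\leq2+2^{i-j}R+C_*\leq K,
\end{equation*}
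while $\rho_j(x',y_{x,j})\geq R>K$. By \eqref{sep}, the center of $U_{x,j}$ is at
distance at least $r_j$ from $\phi_0(\cC_j)$. On the other hand, if
$j'\geq j+q$, then every ball $U_{x',j'}$ lies within distance
$CRr_{j'}\leq r_j/2$ of $\phi_0(\cC_{j'})\subset\phi_0(\cC_j)$. It is therefore
disjoint from $U_{x,j}$. Thus a point of $\R^k$ lies in balls of at most $2q$
different levels. Comparing volumes, we obtain
\begin{equation}\label{whitney}
\sum_j\#\cB_j\,r_j^k\leq CqR^{2k}r_i^k\leq CR^{2k+1}r_i^k.
\end{equation}

Combining \eqref{split}--\eqref{whitney}, we arrive at
\begin{equation*}
\int\Sigma\,dm\leq\left(CC_1^2\,C''(\ell+2)\,\delta+CC_1R^{2k+1}e^{-R}\right)r_i^k.
\end{equation*}
Taking $R$ large and then $\delta$ small gives \eqref{goal}. With \eqref{light},
this closes the induction.
\end{proof}

We now remove the assumption on the entropy drop.

\begin{proposition}\label{count}
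There is $C$ such that, for large $i$ and all $J\geq i$, every $J$-separated
subset $X$ of a unit ball of level $i$ has at most $C\,2^{k(J-i)}$ points.
\end{proposition}

\begin{proof}
Let $\ell$ and $\delta$ be given by Proposition \ref{packing}. We prove the
statement, with a constant $C(q)$, for the sets $X$ whose points satisfy
$\sum_{j\geq i-1}e_j\leq q\delta$. We use induction on the integer $q$, starting
from the empty case $q=-1$. By \eqref{Y}, finitely many steps suffice.

Call $x\in X$ \emph{pinched to level $j$} if $e_{[i-1,j+\ell]}(x)\leq\delta$.
Suppose that $i\leq j\leq J$ and that $X'\subset X\cap B_j(y,K)$. Assume either
that $j=J$, or that no point of $X'$ is pinched to level $j+1$. We claim that
\begin{equation}\label{step}
\#X'\leq C\,(1+C(q-1))\,2^{k(J-j)}.
\end{equation}
If $j>J-\ell-3$, then $\#X'\leq C$ by bounded geometry. Otherwise, the points of
$X'$ satisfy $\sum_{j'\geq j+\ell+2}e_{j'}\leq(q-1)\delta$. We cover $X'$ by
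boundedly many unit balls of level $j+\ell+3$ and apply the induction
hypothesis. This proves \eqref{step}.

If no point of $X$ is pinched to level $i$, then \eqref{step} applies to $X$
itself. Otherwise, for $x\in X$, let $j_x$ be the largest $j\in[i,J]$ such that
some $x^*\in X\cap B_j(x,K')$ is pinched to level $j$. Go through $X$ in order of
increasing $j_x$, and keep $x$ if $\rho_{j_y}(y,x)>K$ for all points $y$ kept
before. The kept points form a set $\cC$ to which Proposition \ref{packing}
applies, so
\begin{equation*}
\sum_{x\in\cC}r_{j_x}^k\leq Cr_i^k.
\end{equation*}
The balls $B_{j_x}(x,K)$, $x\in\cC$, cover $X$. Since
$B_{j_x}(x,K)\subset B_{j_x+1}(x,K')$ and $j_x$ is maximal, \eqref{step} applies
to $X\cap B_{j_x}(x,K)$. Summing over $\cC$ completes the induction.
\end{proof}

A compact set $\Omega\subset M$ is covered by finitely many unit balls of a fixed
large level. By Proposition \ref{count}, it is covered by at most
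$C(\Omega)2^{kJ}$ unit balls of level $J$. Together with \eqref{lower}, this gives
\begin{equation}\label{both}
c\,|t|^{\frac{n-k}{2}}\leq\Vol_{g(t)}(\Omega)\leq C(\Omega)\,|t|^{\frac{n-k}{2}}
\end{equation}
for every compact $\Omega\supset\Omega_0$ and all $t$ near $0$. Taking $\Omega=M$
proves Theorem \ref{C}.

\begin{proof}[Proof of Theorem \ref{A}]
The flow of the soliton is $g(t)=|t|\,\Psi_t^*g$, where
$\partial_t\Psi_t=|t|^{-1}\nabla f\circ\Psi_t$ and $\Psi_{-1}=\mathrm{id}$. Up to
scale, the slices of its limit flows are the pointed limits of $(M,g)$. So $k$ is
the integer in the statement, and $k\geq1$ because $M$ is noncompact.

We have $0\leq S\leq A'$ for some $A'$, where the lower bound is due to Chen
\cite{Ch}. Since $\partial_t(f\circ\Psi_t)=|t|^{-1}(f-S)\circ\Psi_t$, the function
$|t|\,f\circ\Psi_t$ is nonincreasing in $t$, while $|t|\,(f\circ\Psi_t-A')$ is
nondecreasing. Let $\Omega=\{f\leq a\}$, where $a>A'$ is so large that
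$\Omega\supset\Omega_0$. For $t\geq-1$, we obtain
\begin{equation}\label{sublevel}
\{f\leq(a-A')/|t|\}\subset\Psi_t(\Omega)\subset\{f\leq a/|t|\}.
\end{equation}
By \cite{CZ}, $|2\sqrt f-d(p,\cdot)|\leq C$. Thus $\Omega$ is compact, and
$\Psi_t(\Omega)$ lies between two balls about $p$ with radii comparable to
$|t|^{-1/2}$. Finally,
$\Vol_g(\Psi_t(\Omega))=|t|^{-n/2}\Vol_{g(t)}(\Omega)$ is comparable to
$|t|^{-k/2}$, by \eqref{both}.
\end{proof}

\section{Structure at infinity}

It remains to prove Theorem \ref{B}. We first show, for any Type I flow, that
necks account for almost all of the volume at every small scale.

\begin{proposition}\label{most}
Let $\Omega$ be compact and let $\eta>0$. For each $J$, let $X_J\subset\Omega$ be
a $J$-separated set of points $x$ such that $(x,J)$ is not an $\eta$-neck. Then
$\#X_J=o(2^{kJ})$ as $J\to\infty$.
\end{proposition}

\begin{proof}
We will use the following observation twice.

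\smallskip
\noindent$(*)$ \emph{Given $b,\eta'>0$ and $\Lambda\geq1$, there are
$\ell\geq\Lambda$ and $\delta>0$ such that the following holds for large $j$ and
all $J\geq j+\ell$. If $B_j(x,K_0)$ contains a $J$-separated set of at least
$b\,2^{k(J-j)}$ points with $e_{[j-1,j+\ell]}\leq\delta$, then $(x,j')$ is an
$\eta'$-neck for $j-1\leq j'\leq j+\ell$.}
\smallskip

Indeed, by Proposition \ref{count}, such a set contains at least $c\,b\,2^{k\ell}$
points with mutual distances $\rho_{j+\ell}\geq1$. For large $\ell$, Lemma
\ref{spread} applies.

Suppose now that $\#X_J\geq a\,2^{kJ}$ for some $a>0$ and infinitely many $J$. At
each large level $j$, the set $\Omega$ is covered by at most $C_\Omega2^{kj}$ unit
balls whose centers have mutual distances $\rho_j\geq1$. Let $\ell_1$ and
$\delta_1$ be given by $(*)$ with $b=a/(4C_\Omega)$, $\eta'=\eta_0$ and
$\Lambda=1$. Choose $\Lambda_1>\ell_1$ with
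$(\ell_1+2)Y/(\Lambda_1-\ell_1)\leq\delta_1/2$.

By \eqref{Y}, for each of these $J$ there is a level
$j\in[J-\Lambda_1,J-\ell_1]$ at which the average of $e_{[j-1,j+\ell_1]}$ over
$X_J$ is at most $\delta_1/2$. So at least $\frac a2\,2^{kJ}$ points of $X_J$
satisfy $e_{[j-1,j+\ell_1]}\leq\delta_1$. Each ball of the covering contains at
most $C2^{k(J-j)}$ of them, by Proposition \ref{count}. The balls that contain
fewer than $b\,2^{k(J-j)}$ account for at most $\frac a4\,2^{kJ}$. Hence at least
$c\,2^{kj}$ balls contain $b\,2^{k(J-j)}$ or more. Here and below, $c$ depends on
$a$ and $\Omega$ but not on $J$. By $(*)$, we can select a set
$X_J'\subset X_J$ with $\#X_J'\geq c\,2^{kj}$, such that the balls $B_j(x,K_0)$,
$x\in X_J'$, are disjoint and each $(x,j-1)$ is an $\eta_0$-neck.

Let $\ell_2$ and $\delta_2$ be given by $(*)$ with $b=c_0/2$, $\eta'=\eta$ and
$\Lambda=\Lambda_1$. Take $J^*\geq j+\ell_2$ and a maximal $J^*$-separated set
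$X^*\subset M$. For $x\in X_J'$, Lemma \ref{neck} shows that $B_j(x,K_0)$ contains
at least $c_0\,2^{k(J^*-j)}$ points of $X^*$. Since $j\leq J\leq j+\ell_2$ and
$(x,J)$ is not an $\eta$-neck, $(*)$ forces at least
$\frac{c_0}{2}\,2^{k(J^*-j)}$ of them to have $e_{[j-1,j+\ell_2]}>\delta_2$. By
\eqref{nest}, all these balls lie in a fixed compact set $\Omega'$. Therefore
\begin{equation*}
\sum_{z\in X^*\cap\Omega'}e_{[j-1,j+\ell_2]}(z)\geq c\,\delta_2\,2^{kJ^*}.
\end{equation*}

Apply this to $Q$ values of $J$ for which the intervals $[j-1,j+\ell_2]$ are
disjoint, with one large $J^*$. By \eqref{Y} and Proposition \ref{count},
\begin{equation*}
Q\,c\,\delta_2\,2^{kJ^*}\leq Y\,\#(X^*\cap\Omega')\leq C(\Omega')\,Y\,2^{kJ^*}.
\end{equation*}
This is absurd for large $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\Omega=\{f\leq a\}$ as in \eqref{sublevel}, and take the sets $X_J$ in
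Proposition \ref{most} to be maximal. We see that the points $x\in\Omega$ for
which $(x,J)$ is not an $\eta$-neck have $g(t_J)$-volume $o(r_J^{n-k})$. Now
$(x,J)$ is an $\eta$-neck exactly when $(M,g,\Psi_{t_J}(x))$ is $\eta$-close to a
cylinder with $\mathrm{diam}\,F\leq C_*$. By \eqref{sublevel}, the points of
$B_p(r)$ where this closeness fails have volume $o(r^k)$. In view of Theorem
\ref{A}, the first assertion follows.

For the second, let $D(r)=\{2\sqrt f\leq r\}$ and $V(r)=\Vol\,D(r)$. For large
$r$, we have $|\nabla f|\geq r/4$ on $\partial D(r)$. Also
$\Delta f=\frac n2-S\leq\frac n2$. The divergence theorem and the co-area formula
give $V'(r)\leq CV(r)/r$. So for fixed $\sigma$, the layer
$D(r+\sigma)\setminus D(r-\sigma)$ has volume $O(r^{k-1})$. In particular, we may
replace $B_p(r)$ by $D(r)$.

Put $\Phi=S-\frac{n-k}{2}$ and, for large $\sigma$,
\begin{equation*}
\Phi_\sigma(x)=\int_{B_x(\sigma)}\frac{\Phi(y)}{\Vol\,B_y(\sigma)}\,dv(y).
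\end{equation*}
This function is bounded, and $2\sqrt f$ is $1$-Lipschitz. So Fubini's theorem
gives
\begin{equation*}
\int_{D(r)}\Phi=\int_{D(r)}\Phi_\sigma+O(r^{k-1}).
\end{equation*}

On a cylinder $F\times\R^k$, the traced soliton equation of $F$ gives
$\int_F\Phi=0$. If $\mathrm{diam}\,F\leq C_*$, a ball of radius $\sigma$ lies
between the products of $F$ with Euclidean balls of radii $\sigma-C_*$ and
$\sigma$. Consequently $|\Phi_\sigma|\leq C/\sigma$ on every such cylinder whose
scalar curvature is bounded by $A'+1$. With a larger $C$, the same bound holds at
the points of $M$ that are $\eta$-close to a cylinder of this diameter, provided
$\eta$ is small in terms of $\sigma$. The remaining points of $D(r)$ have volume
$o(r^k)$. Hence
\begin{equation*}
\limsup_{r\to\infty}\frac{1}{V(r)}\left|\int_{D(r)}\Phi\right|\leq\frac C\sigma.
\end{equation*}
Letting $\sigma\to\infty$ completes the proof.
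\end{proof}

\end{document}
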